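\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\xistd}{\xi_{\mathrm{std}}}
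\DeclareMathOperator{\age}{age}

\title{Exact orbifold fillings of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the contact link of an isolated terminal cyclic quotient singularity $\CC^n/G$ has only one exact orbifold filling up to diffeomorphism, namely $\DD^{2n}/G$. This settles two conjectures of Zhou for all cyclic groups. It applies, for example, to $\RP^{2n-1}$ for all $n\ge 3$ and to $L(k;1,\ldots,1)$ for all $k<n$. We also show that the terminal hypothesis cannot be dropped, even though the singularities are rigid for $n\ge3$: for $k\ge2$, the lens space $L(k;1,1,1)$ is exactly fillable if and only if $k\ge 4$. The fillings are built from Jouanolou's foliations of $\CP^2$. Lastly, in every odd dimension at least $5$ we find infinitely many contact manifolds with no exact orbifold cobordism between any two of them.
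\end{abstract}

\maketitle

\section{Introduction}
Let $G\subset U(n)$ be a finite group acting freely on the unit sphere. The link $(S^{2n-1}/G,\xistd)$ of the singularity $\CC^n/G$ bounds the exact symplectic orbifold $\DD^{2n}/G$. For $n=2$, smoothings of the singularity give further exact fillings, and for lens spaces the fillings were classified by Lisca \cite{Lis}. For $n\ge3$, the singularity is rigid by a theorem of Schlessinger \cite{Sch}, and if $G\neq 1$ the link has no Weinstein filling \cite[\S 2.1]{ZhoQ}. One may ask whether exact fillings are just as rigid.

The model case is the Eliashberg--Floer--McDuff theorem \cite{McD}, which says that an exact filling of the standard sphere is diffeomorphic to a ball. Eliashberg conjectured that $(\RP^{2n-1},\xistd)$ has no exact filling for $n\ge3$. This was proved by Zhou \cite{ZhoRP} when $n$ is not a power of $2$, by Ghiggini--Niederkr\"uger \cite{GN} for odd $n$, and by Zhou \cite{ZhoQ} in general. Gironella--Zhou \cite{GZ} introduced symplectic cohomology for exact orbifold fillings. They used it to show that an exact orbifold filling of $\RP^{2n-1}$ has exactly one singular point if $n$ is not a power of $2$ \cite[Theorem G]{GZ}, and they bounded the isotropy groups in fillings of $L(k;1,\ldots,1)$ \cite[Theorem F]{GZ}.

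In this paper we determine the exact orbifold fillings of all lens spaces that are links of terminal singularities. We then show that rigidity fails for other lens spaces.

\subsection{Uniqueness of exact orbifold fillings}
If $h\in U(n)$ has eigenvalues $e^{2\pi\ii\vartheta_j}$ with $0\le\vartheta_j<1$, put $\age(h)=\sum_j\vartheta_j$. By the Reid--Tai criterion, $\CC^n/G$ is \emph{terminal} if and only if $\age(h)>1$ for all $h\ne1$ in $G$. For instance, $L(k;1,\ldots,1)$ is the link of a terminal singularity if and only if $k<n$.

Zhou made two conjectures about terminal singularities with $G\ne 1$: the link has no exact filling, and its exact orbifold filling is unique up to diffeomorphism \cite[\S\S 1.3--1.4]{ZhoQ}. He proved the first for $n=3$, for odd $n$ when $G$ has an even number of conjugacy classes, and for a list of further groups. He proved the second for $\RP^{2n-1}$ with $n$ odd. Our first result proves both for every cyclic group.

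\begin{thmintro}\label{thm:unique}
Let $n\ge3$ and let $G\subset U(n)$ be a nontrivial finite cyclic group that acts freely on $S^{2n-1}$, with $\CC^n/G$ terminal. Then every exact orbifold filling of $(S^{2n-1}/G,\xistd)$ is diffeomorphic, as an orbifold, to $\DD^{2n}/G$. In particular, it has exactly one singular point, whose isotropy group is $G$, and no exact filling is a manifold.
\end{thmintro}

\begin{remark}
If $n$ is an odd prime, Theorem \ref{thm:unique} proves both conjectures in full. Indeed, by the classification of spherical space forms \cite{Wol}, a non-cyclic $G$ would then be irreducible and metacyclic and would contain the scalar $e^{2\pi\ii/n}$, which has age $1$.
\end{remark}

\subsection{Existence of exact fillings}
In view of Schlessinger's theorem, the most optimistic statement would be Theorem \ref{thm:unique} for all $n\ge3$ without the terminal hypothesis. This is false. In dimension $5$ we find the precise threshold for the lens spaces with equal weights.

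\begin{thmintro}\label{thm:five}
Let $k\ge2$. Then $(L(k;1,1,1),\xistd)$ has an exact filling by a manifold if and only if $k\ge4$. For $k\ge4$, the disk bundle of $\cO(-k)\to\CP^2$ carries a Liouville form that fills it.
\end{thmintro}

Thus the link of a rigid quotient singularity can be exactly fillable, and it then has at least two exact orbifold fillings. The fillings in Theorem \ref{thm:five} are simply connected Liouville $6$-manifolds with $H_4\ne0$, so they carry no Weinstein structure. The case $k=2$ is known from the works cited above. We are not aware of an earlier result for any $k\ge3$.

\subsection{Obstructions to exact cobordisms}
Pairs of contact manifolds with no exact orbifold cobordism in either direction were found in \cite[Corollary I]{GZ}. Theorem \ref{thm:unique} gives infinite families.

\begin{corintro}\label{cor:cob}
Let $n\ge3$ and let $Y_k$ be the $(2n-1)$-dimensional lens space $L(k;1,\ldots,1,-1)$ with its standard contact structure. If $k,l\ge2$ are distinct, there is no exact orbifold cobordism from $Y_k$ to $Y_l$.
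\end{corintro}

\begin{remark}
We do not prove Zhou's conjectures for non-cyclic groups. We also leave open whether $L(3;1,1,1)$ has a unique exact \emph{orbifold} filling, and whether $L(k;1,\ldots,1)$ is exactly fillable for some $k\ge n\ge4$.
\end{remark}

\subsection*{Comparison with earlier methods}
The arguments in \cite{ZhoRP,ZhoQ} use Floer theory to constrain the cohomology of a filling, and then look for a topological contradiction. This leads to arithmetic conditions on $n$ and $G$. We show instead that $G$ injects into the fundamental group of the filling, in two steps.

The first step proves that the rational first Chern class vanishes. It combines the index filtration of \cite{ZhoQ} with the connection on equivariant Floer cohomology, which goes back to Givental \cite{Giv} and was constructed by Seidel \cite{Sei}. The second step uses an orbifold version of the family of spheres in \cite{McD}. Families of spheres are also used to study the low-degree topology of fillings in \cite{GN} and, for $ST^*\RP^n$, in \cite{ZhoCP}.

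The construction in Theorem \ref{thm:five} uses Sullivan's duality between forms and structure cycles \cite{Sul}. It is similar in spirit to the construction of Liouville domains from Anosov flows \cite{Mit}.

\subsection*{Organization of the paper}
In \S\ref{S2} we collect facts on fillings and Reeb orbits. In \S\ref{S3} we prove that the first Chern class vanishes. Theorem \ref{thm:unique} and Corollary \ref{cor:cob} are proved in \S\ref{S4}. Theorem \ref{thm:five} is proved in \S\ref{S5}, which can be read independently.

\section{Exact orbifold fillings of lens spaces}\label{S2}
In \S\S\ref{S2}--\ref{S4}, $n\ge3$ and $G\subset U(n)$ is a diagonal cyclic group that acts freely on the sphere, with $\CC^n/G$ terminal. We put $Y=S^{2n-1}/G$. An \emph{exact orbifold filling} of $Y$ is a compact connected orbifold $W$ with boundary $Y$ and a $1$-form $\lambda$, such that $\rd\lambda$ is symplectic, the Liouville field points outwards, and $\ker\lambda|_Y=\xistd$. We write $\widehat W$ for the completion and $W^\circ$ for the smooth locus.

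\subsection{Singularities and covers}
We use the following results of Gironella--Zhou.
\begin{enumerate}
\item[(GZ1)] $W$ has finitely many singular points. Each is symplectically modeled on $\CC^n/H$ for some $H\subset U(n)$ acting freely on the sphere \cite[\S 2.2]{GZ}.
\item[(GZ2)] $SH^*(\CC^n/G;\QQ)=0$ \cite[Theorem B]{GZ}.
\item[(GZ3)] An exact orbifold filling of $(S^{2n-1},\xistd)$ is a manifold diffeomorphic to the ball \cite[Theorem C]{GZ}.
\end{enumerate}
By (GZ1), $H^2(W;\QQ)=H^2(W^\circ;\QQ)$, and every finite cover of $W^\circ$ extends to an exact orbifold covering $W$.

\begin{lemma}\label{lem:cover}
Every finite connected orbifold cover of $W$ has connected boundary.
\end{lemma}
\begin{proof}
Each boundary component is $S^{2n-1}/G'$ for a subgroup $G'\subset G$, so it is the link of a terminal singularity or of a smooth point. Isolated orbifold points can be resolved symplectically by a local modification \cite{CFM}, which gives a connected strong filling of the boundary. By \cite[\S 1.2]{ZhoQ}, or \cite{McD} if $G'=1$, a connected strong filling having such a link as one boundary component has no other.
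\end{proof}

\subsection{Reeb dynamics}
Give $Y$ the contact form of an irrational ellipsoid, with Reeb flow $z_j\mapsto e^{2\pi\ii t/b_j}z_j$. All Reeb orbits are non-degenerate and lie on the coordinate axes. Let $\gamma$ be an orbit of period $T$ that is closed up by $h\in G$, and let $e^{2\pi\ii\vartheta_j}$, $0\le\vartheta_j<1$, be the diagonal entries of $h$. With the rational Conley--Zehnder index of \cite[\S 3.3]{GZ}, the SFT degree of $\gamma$ is
\[
\deg\gamma:=\mu_{\rm CZ}(\gamma)+n-3=2\sum_{j=1}^n\lfloor T/b_j-\vartheta_j\rfloor+2\age(h)+2n-4 .
\]
For $h\ne1$, every term of the sum is at least $-1$, and the term of the axis containing $\gamma$ is at least $0$. Hence $\deg\gamma\ge2\age(h)-2$. For $h=1$ we get $\deg\gamma\ge2n-2$. Therefore
\begin{equation}\label{eqn:positive}
\deg\gamma>0\ \text{ for every }\gamma,\qquad \deg\gamma\to\infty\ \text{ as }T\to\infty .
\end{equation}
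All orbits are elliptic, so a plane asymptotic to one of them has even Fredholm index, in any filling.

\section{Symplectic cohomology and the first Chern class}\label{S3}
The goal of this section is the following.

\begin{prop}\label{prop:c1}
For every exact orbifold filling $W$ of $Y$, we have $c_1(W)=0$ in $H^2(W;\QQ)$.
\end{prop}

\subsection{Geometric setup}
Let $N$ be a common multiple of $|G|$ and the orders of the isotropy groups of $W$. Then $\cK=(\det_\CC T\widehat W)^{\otimes N}$ is a line bundle on the underlying space of $\widehat W$. Put $\eta=c_1(\cK)/N=c_1(W)$. By the \emph{end} we mean the union of $\widehat W\setminus W$ and a collar of $Y$ in $W$. Over the end, $\cK$ has the \emph{canonical trivialization} $(\partial_{z_1}\wedge\dots\wedge\partial_{z_n})^{\otimes N}$.

We use the $S^1$-equivariant Floer complex over $\QQ$ from \cite[\S 3]{GZ}, for a Hamiltonian that vanishes on $W$ and has slope $a$ at infinity; see \cite{BO} for the manifold case. This is the Floer complex of the Borel construction $(\cL\times S^\infty)/S^1$ of the free loop space $\cL$. Its generators are $xu^{-i}$, where $x$ is an orbit, $i\ge0$ and $|u|=2$. We write $\QQ[u^{-1}]$ for the $\QQ[u]$-module $\QQ[u^{\pm1}]/u\QQ[u]$.

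The constant orbits span a subcomplex $C_0$. It is the direct sum of a Morse complex of $W$ and the twisted sectors, tensored with $\QQ[u^{-1}]$. The quotient $C_+$ is spanned by non-constant orbits. Each Reeb orbit $\gamma$ of period less than $a$ gives two of them, of degrees $2n-3-\deg\gamma$ and $2n-4-\deg\gamma$. Besides this rational degree there is the usual $\ZZ/2$-grading, which we call parity.

Since $\eta$ is not yet known to vanish, we lift the complex to the $\ZZ$-cover $\widetilde\cL\to\cL$ of loops equipped with a homotopy class of trivializations of $\cK$. The generators become $x\sigma^cu^{-i}$ with $c\in\frac1N\ZZ$. Here $c=0$ stands for the canonical trivialization if $x$ is non-constant, and for a constant trivialization if $x$ is constant. Let $c(w)$ be $1/N$ times the relative Chern number of $\cK$ along a trajectory $w$. Then $w$ carries the weight $\sigma^{-c(w)}$. Before dividing by $\RR$, the space of trajectories from $xu^{-i}$ to $yu^{-j}$ has dimension
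\[
|yu^{-j}|-|xu^{-i}|+2c(w).
\]
So the differential has degree $1$ if we let $\sigma$ be even of degree $-2$. From now on $C_0$ and $C_+$ denote the lifted complexes. Composing the connecting map with the projection that forgets the twisted sectors gives a $\QQ[\sigma^{\pm1/N},u]$-linear map of degree $1$,
\[
\Phi\colon H^*(C_+)\longrightarrow\cH:=H^*(W;\QQ)\otimes\QQ[\sigma^{\pm1/N}]\otimes\QQ[u^{-1}].
\]

Put $d_*=-1-2n^2N$. By \eqref{eqn:positive}, we can fix $a$ so large that Reeb orbits of period greater than $a$ would only give generators of degree less than $d_*-2$. Only finitely many powers of $u$ will be used, so $S^\infty$ can be replaced by a sphere of large finite dimension.

\subsection{Neck-stretching}
Fix a point $q$ in the collar, and stretch the neck along a copy of $Y$ in the collar that separates $q$ from the interior of $W$. The $H^0(W)$-component of $\Phi$ counts planes with center at $q$ \cite[\S 3.6]{GZ}. We regard these as trajectories whose output has degree $0$. The next lemma is a form of the index filtration in \cite{ZhoQ}.

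\begin{lemma}\label{lem:neck}
For generic data with a sufficiently long neck, the following holds. Let $w$ be a trajectory from a non-constant orbit to a non-constant orbit or to $q$, in a moduli space of dimension $d\in\{1,2\}$ before dividing by $\RR$. Then either $w$ lies in the end and $c(w)=0$, or $c(w)<0$.
\end{lemma}
\begin{proof}
Otherwise there are trajectories with $c(w)\ge0$ that leave the end, for arbitrarily long necks. As in \cite{ZhoI,ZhoII}, a subsequence converges to a building \cite{BEHWZ}. Its top level is a possibly broken trajectory in the symplectization, with the same input and output and with $r\ge1$ negative punctures at Reeb orbits $\gamma_1,\ldots,\gamma_r$. The virtual dimension of the top level is
\[
d'=d-2c(w)-\sum_i\deg\gamma_i,
\]
and $d'<d$ by \eqref{eqn:positive}. The part of the building below each puncture is topologically a plane, so it has even index. Hence $d'\equiv d \pmod 2$, and so $d'\le0$. But the top level is regular for generic data and is not invariant under $\RR$-translation, so $d'\ge1$.
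\end{proof}

By Lemma \ref{lem:neck}, the generators with $c\ge0$ span a subcomplex $F\subset C_+$. Put
\[
P=H^*(F),\qquad \bar P=H^*(F/\sigma^{1/N}F).
\]
We also write $\Phi$ for the induced map $P\to\cH$.

\begin{lemma}\label{lem:P}
In degrees at least $d_*$, the following hold.
\begin{enumerate}
\item The map $P\to\bar P$ is onto, with kernel $\sigma^{1/N}P$.
\item The map $u\colon\bar P^{d}\to\bar P^{d+2}$ is onto.
\item There is $y_0\in P^{-1}$ such that $\Phi(y_0)$ has a nonzero component in $H^0(W;\QQ)\sigma^0u^0$.
\item Every exponent of $\sigma$ that occurs in $\Phi(P)$ is at least $1-n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:neck} both to $W$ and to $\DD^{2n}/G$, with the same data on the end. For $\DD^{2n}/G$, all trajectories have $c(w)=0$. So $F/\sigma^{1/N}F$ is the positive equivariant complex of $\DD^{2n}/G$, and the two counts of planes through $q$ agree modulo $\sigma^{1/N}$. By (GZ2) and the filtration by powers of $u^{-1}$, the equivariant symplectic cohomology of $\CC^n/G$ vanishes. In our range of degrees, the connecting map is therefore an isomorphism
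\[
\bar P^*\cong\big(H_{\rm CR}(\CC^n/G;\QQ)\otimes\QQ[u^{-1}]\big)^{*+1}.
\]
This proves (2), and shows that $\bar P$ has odd parity.

The complex $F$ vanishes in degrees greater than $2n-3$. Consider the long exact sequence of $0\to F\xrightarrow{\sigma^{1/N}}F\to F/\sigma^{1/N}F\to0$. By downward induction on the degree, it shows that $P$ has odd parity too. So its connecting maps vanish, which gives (1). For (3), lift the class in $\bar P^{-1}$ that corresponds to $1\in H^0_{\rm CR}(\CC^n/G;\QQ)$.

Finally, let $y\in P^d$ and suppose that $\Phi(y)$ contains a nonzero term $\alpha\sigma^cu^{-i}$. Then $u^iy\neq0$, so $d+2i\le2n-3$. Since $|\alpha|-2c-2i=d+1$, we get $2c\ge2-2n$, which is (4).
\end{proof}

\subsection{The connection}
The following operator plays the role of the connection in \cite{Giv,Sei}. We define it as a cap product.

\begin{lemma}\label{lem:connection}
There is an operator $\nabla$ of degree $2$ on $P$ with $\nabla P\subset\sigma^{1/N}P$ and the following property, for a fixed sign $\epsilon=\pm1$. If $\Phi(y)=\sum_c\Phi_c(y)\sigma^c$, then
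\begin{equation}\label{eqn:connection}
\Phi_c(\nabla y)=(\eta+\epsilon cu)\,\Phi_c(y).
\end{equation}
\end{lemma}
\begin{proof}
Define a line bundle $\overline\cK$ on $\widetilde\cL$ as follows. Its fiber over a loop $x$ consists of pairs $(s,z)$, where $s$ is a nowhere vanishing section of $x^*\cK$ in the given homotopy class and $z\in\CC$, modulo
\[
(e^fs,z)\sim(s,e^{\int_{S^1}f}z),\qquad f\colon S^1\to\CC .
\]
Rotation of loops makes $\overline\cK$ equivariant, so it descends to the Borel construction. It has two properties.
\begin{enumerate}
\item[(i)] Over loops in the end with the canonical trivialization $s$, the pair $(s,1)$ is an invariant nowhere vanishing section.
\item[(ii)] Over constant loops with the trivialization labelled by $c$, it is the bundle $\cK$, with $S^1$ acting by weight $\epsilon Nc$.
\end{enumerate}

Let $\nabla$ be the cap product with $c_1(\overline\cK)/N$ in the sense of Floer \cite{Flo}. That is, choose a generic section of $\overline\cK$ that extends the one in (i) and is nonzero at the generators. Count, with weight $1/N$, the parametrized trajectories in $2$-dimensional moduli spaces whose value at time zero is a zero of the section. Only the moduli spaces of the Floer equation itself are involved, so the transversality results of \cite[\S 3.4]{GZ} apply.

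The operator $\nabla$ is a chain map. It preserves $C_0$ and its splitting into untwisted and twisted parts, so it commutes with $\Phi$. Trajectories in the untwisted part of $C_0$ are gradient lines in $W\times\CP^\infty$. By (ii), $\nabla$ thus acts on the coefficient of $\sigma^c$ in $\cH$ as multiplication by $\eta+\epsilon cu$.

By Lemma \ref{lem:neck} with $d=2$, the operator $\nabla$ does not lower the exponent of $\sigma$ on $C_+$. A trajectory that starts and ends with exponent $0$ lies in the end, where the section does not vanish by (i). Hence $\nabla F\subset\sigma^{1/N}F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:c1}]
For $d_*\le d\le-1$, let $m(d)$ be the smallest exponent of $\sigma$ that occurs in $\Phi(P^{\ge d})$. By Lemma \ref{lem:P}(3) and (4), $m(d)\in\frac1N\ZZ\cap[1-n,0]$. Clearly $m$ is monotone. Evaluating it at $-1-2ni$ for $0\le i\le Nn$, we find $d\le-1$ with $d-2n\ge d_*$ and $m(d)=m(d-2n)=:c$.

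In degrees at least $d-2n$, the map $\Phi_c$ vanishes on $\sigma^{1/N}P$ by the minimality of $c$. By Lemma \ref{lem:P}(1), it descends to a $u$-linear map on $\bar P$ in those degrees. Since $\nabla y\in\sigma^{1/N}P$, equation \eqref{eqn:connection} gives
\begin{equation}\label{eqn:leading}
(\eta+\epsilon cu)\,\Phi_c(y)=0\qquad\text{for all }y\in P^{\ge d-2n}.
\end{equation}

Suppose that $c<0$. As $\eta^n=0$, equation \eqref{eqn:leading} implies $\Phi_c(u^ny)=u^n\Phi_c(y)=0$. By Lemma \ref{lem:P}(2), every class in $\bar P^{\ge d}$ has the form $u^ny$ with $y\in\bar P^{\ge d-2n}$. So $\Phi_c$ vanishes on $P^{\ge d}$, contradicting $m(d)=c$.

Hence $c=0$, and \eqref{eqn:leading} gives $\eta\,\Phi_0(y_0)=0$. The class $\Phi_0(y_0)$ has degree $0$, and its coefficient of $u^0$ is a nonzero element of $H^0(W;\QQ)$. Therefore $\eta=0$.
\end{proof}

\section{Restrictions on the fundamental group}\label{S4}
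The main step towards Theorem \ref{thm:unique} is the following.

\begin{prop}\label{prop:H1}
If $G\ne1$, then $H_1(W^\circ;\ZZ)\ne0$ for every exact orbifold filling $W$ of $Y$.
\end{prop}

Until the end of its proof, we assume that $G\ne1$ and $H_1(W^\circ;\ZZ)=0$. Then $H^2(W^\circ;\ZZ)$ is torsion-free, so Proposition \ref{prop:c1} shows that the canonical bundle of $W^\circ$ is trivial. Its restriction to a link $S^{2n-1}/H$ is the flat bundle given by the determinant. Thus $G$ and all isotropy groups of $W$ lie in $SU(n)$, and all ages are integers. In particular,
\begin{equation}\label{eqn:ages}
\age(h)\ge2\ \text{ for }1\ne h\in G,\qquad\age(h)\ge1\ \text{ for }h\neq1\text{ in an isotropy group of }W.
\end{equation}

\subsection{A partial compactification}
We may assume that $\widehat W\setminus W=(\CC^n\setminus\DD^{2n})/G$ with its standard Liouville form. Write $z=(z_1,z')\in\CC\times\CC^{n-1}$, and compactify the first factor:
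\[
Z=W\cup\big((\CP^1\times\CC^{n-1})\setminus\DD^{2n}\big)/G,\qquad D=\{z_1=\infty\}=\CC^{n-1}/G .
\]
The singular points of $Z$ are those of $W$ and the point $o=(\infty,0)\in D$. Give $\CP^1$ a rotation-invariant area form that is standard on $\{|z_1|\le2\}$. This makes $Z$ symplectic. Let $J$ be a compatible almost complex structure that is standard outside $W$ and near the singular points.

By a \emph{sphere} we mean a non-constant $J$-holomorphic orbifold map $v$ of genus zero to $Z$. Near a point $t$ of the domain that is mapped to a singular point, it has the form
\[
v(s)=\big(s^{\vartheta_1}f_1(s),\ldots,s^{\vartheta_n}f_n(s)\big),\qquad0<\vartheta_j\le1,
\]
with $f_j$ holomorphic, in linear coordinates that diagonalize the monodromy $h_t$. Put $\iota_t=\sum_j\vartheta_j$. This is the age of $h_t$ in the local model if $h_t\ne1$, and it is $n$ if $h_t=1$. As in the manifold case, every sphere is a branched cover of a simple one.

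Let $\deg v=v\cdot D$, a rational number. The symplectic form is exact on $Z\setminus D$, so the area of $v$ is $\deg v$ times the area of $\CP^1$. In particular $\deg v>0$. Since $D$ contains no sphere, $\deg v$ is a sum of positive local intersection numbers, and those at points of $D\setminus\{o\}$ are integers.

The links have $H^1(\,\cdot\,;\ZZ)=0$. So $\rd z_1\wedge\dots\wedge\rd z_n$ extends to a nowhere vanishing section of the canonical bundle of $\widehat W$. It has a double pole along $D$, and therefore $c_1(v)=2\deg v$. By the orbifold index formula \cite{CR}, unparametrized simple spheres with given monodromies have expected complex dimension
\begin{equation}\label{eqn:dim}
n-3+2\deg v+\sum_t(1-\iota_t).
\end{equation}

The function $|z'|^2$ is plurisubharmonic on $Z\setminus W$ and is at most $1$ on $\partial W$. By the maximum principle, a sphere that meets $\{|z'|>1\}$ or avoids the interior of $W$ covers a \emph{vertical sphere} $\CP^1\times\{z'\}$ with $|z'|\ge1$. Vertical spheres are embedded and regular, and have degree $1$. Every other simple sphere has injective points in the region where $J$ can be perturbed. We may therefore choose $J$ so that all simple spheres are regular, by the usual argument \cite[Chapter 3]{MS}.

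Call a simple sphere of degree at most $1$ \emph{bad} if it passes through $o$, or if it passes through a singular point of $W$ with trivial monodromy.

\begin{lemma}\label{lem:bad}
Every moduli space of bad spheres has complex dimension at most $n-3$.
\end{lemma}
\begin{proof}
By \eqref{eqn:ages}, points mapped to singular points of $W$ have $1-\iota_t\le0$. If $v$ avoids $o$, then $\deg v=1$ and some $\iota_t$ equals $n$. In this case \eqref{eqn:dim} is at most $0$.

Suppose that $v$ passes through $o$, where we use the coordinates $(1/z_1,z')$. Since $\deg v\le1$, the sphere meets $D$ only at $o$, and the local intersection number at each $t\in v^{-1}(o)$ is exactly $\vartheta_1$. So $t$ contributes $2\vartheta_1+1-\iota_t$ to \eqref{eqn:dim}. If $h_t=1$, this is $3-n\le0$. Otherwise $h_t\in G$ acts on $z_1$ by $e^{2\pi\ii(1-\vartheta_1)}$. Its age as an element of $G$ is then $\age(h_t)=\iota_t+1-2\vartheta_1$, and the contribution is $2-\age(h_t)$. This is at most $0$ by \eqref{eqn:ages}.
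\end{proof}

\subsection{Spheres through a surface}
\begin{proof}[Proof of Proposition \ref{prop:H1}]
Let $\cM$ be the space of unparametrized spheres of degree $1$ that avoid all singular points, with one marked point. Such spheres are simple, so $\cM$ is an oriented manifold, of real dimension $2n$ by \eqref{eqn:dim}. There are two evaluation maps,
\[
\ev\colon\cM\to Z,\qquad\ev_\infty\colon\cM\to D\setminus\{o\}=(\CC^{n-1}\setminus\{0\})/G .
\]
The first evaluates at the marked point, and the second at the unique intersection with $D$. Over $\{|z'|>1\}$, the map $\ev$ is a diffeomorphism, since all spheres there are vertical.

Since $n\ge3$, we have $H_1(D\setminus\{o\};\ZZ)=G$. Choose a loop $\Gamma'$ in $\{|z'|=2\}/G$ that represents a generator, and put $\Gamma=\{0\}\times\Gamma'\subset\widehat W$. By assumption, $\Gamma$ bounds a smooth map from a compact oriented surface $\Sigma$ to the smooth locus of $\widehat W$.

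By Lemma \ref{lem:bad}, the bad spheres sweep out a countable union of images of manifolds of real dimension at most $2n-4$. They do not meet $\{|z'|>1\}$. After perturbing $\Sigma$ away from its boundary, we can thus assume that it misses all bad spheres and is transverse to $\ev$. Then
\[
M=\cM\times_Z\Sigma
\]
is an oriented surface. Its boundary is a single circle, formed by the vertical spheres through $\Gamma$.

We claim that $M$ is compact. The spheres in $M$ have fixed area and stay in a compact set. So every sequence in $M$ has a subsequence converging to an orbifold stable map of degree $1$ \cite{CR}. Some non-constant component $v$ of the limit meets $\Sigma$. The underlying simple sphere of $v$ is not bad, so it avoids $o$ and has integer degree. Hence $v$ is simple of degree $1$, and it is the only non-constant component.

Suppose that $v$ maps a point $t$ to a singular point of $W$. As no energy is lost, the approximating spheres fill a small loop around $t$ by a disk in a punctured neighborhood of that singular point. So $h_t=1$ and $v$ is bad, which is impossible. Thus $v$ avoids the singular points, and the sequence converges in $M$. This proves the claim.

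Now $\ev_\infty$ maps the compact oriented surface $M$ to $D\setminus\{o\}$ and sends $\partial M$ to $\Gamma'$. So the generator of $H_1(D\setminus\{o\};\ZZ)=G$ vanishes, contradicting $G\ne1$.
\end{proof}

\subsection{Uniqueness of the filling}
\begin{proof}[Proof of Theorem \ref{thm:unique}]
By Proposition \ref{prop:H1}, $W$ has a connected cover of prime degree. By Lemma \ref{lem:cover}, this cover is an exact orbifold filling of $S^{2n-1}/G'$ for a proper subgroup $G'\subset G$. The singularity $\CC^n/G'$ is again terminal. Repeating the argument, we obtain a finite cover $\widetilde W$ with boundary $S^{2n-1}$. By (GZ3), $\widetilde W$ is a smooth ball. It is therefore the universal cover, and its deck group restricts to $G$ on the boundary.

So $W=\widetilde W/G$ for a smooth action that is free outside a finite set. By Smith theory, the fixed set of a subgroup of prime order $p$ is $\ZZ/p$-acyclic, so it is a single point. Since $G$ is abelian, this point is fixed by all of $G$. It follows that there is exactly one non-free point, and its stabilizer is $G$.

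Remove a small invariant ball around this point. The quotient of what remains is an $h$-cobordism between two lens spaces of dimension at least $5$. By Atiyah--Bott and Milnor \cite[\S 12]{Mil}, such an $h$-cobordism is diffeomorphic to a product, and its two ends are isometric. Hence $W$ is diffeomorphic to $\DD^{2n}/G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cob}]
The nontrivial elements of the group defining $Y_k$ have ages $1+(n-2)j/k$ for $0<j<k$, so Theorem \ref{thm:unique} applies to every $Y_k$. Given a cobordism from $Y_k$ to $Y_l$, glue $\DD^{2n}/(\ZZ/k)$ to its negative end. The result is an exact orbifold filling of $Y_l$ with a singular point of order $k$. Hence $k=l$.
\end{proof}

\section{Exact fillings of $L(k;1,1,1)$}\label{S5}

\subsection{Existence for $k\ge4$}
Put $d=k-2\ge2$. On $\CC^3$ consider the vector fields
\[
R=x_0\partial_0+x_1\partial_1+x_2\partial_2,\qquad V=x_1^d\partial_0+x_2^d\partial_1+x_0^d\partial_2,
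\]
and the holomorphic $1$-form $\Theta=\iota_R\iota_V(\rd x_0\wedge\rd x_1\wedge\rd x_2)$. It is homogeneous of degree $k$ and vanishes on $R$.

The complement of the zero section in $\cO(-k)$ is $(\CC^3\setminus\{0\})/(\ZZ/k)$. Over $\{x_0\ne0\}$ we use the coordinates $y=(x_1/x_0,x_2/x_0)$ and $w=x_0^k$, and similarly over the other charts. Then
\[
\Theta=w\,\theta,\qquad\rho:=|x|^{2k}=e^{\varphi}|w|^2,\qquad\varphi=k\log(1+|y|^2),
\]
where $\theta$ is a holomorphic $1$-form in $y$. In particular, $\Theta$ and $\rho$ extend smoothly to $\cO(-k)$. The local forms $\theta$ define a section of $\Omega^1_{\CP^2}\otimes\cO(k)$. Put
\[
\omega_0=\ii\,\partial\bar\partial\varphi,\qquad\chi=\ii\,e^{-\varphi}\theta\wedge\bar\theta,\qquad\kappa=\rd\theta-\partial\varphi\wedge\theta .
\]
Here $\omega_0$ is a K\"ahler form on $\CP^2$, $\chi$ is a globally defined semipositive $(1,1)$-form, and $\kappa$ is an $\cO(k)$-valued $(2,0)$-form.

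The kernel of $\theta$ is Jouanolou's foliation of degree $d$. Jouanolou proved that it has no invariant algebraic curve for $d\ge2$ \cite{Jou}. It has $d^2+d+1$ singular points, which are permuted transitively by its diagonal symmetries. At $[1:1:1]$ the eigenvalues are $de^{\pm2\pi\ii/3}-1$. Thus the ratio of the eigenvalues is non-real at every singular point.

The next lemma is known in foliation theory, see \cite{Bru,FS}. We include the short proof.

\begin{lemma}\label{lem:current}
If $T$ is a closed positive current of bidimension $(1,1)$ on $\CP^2$ with $T(\chi)=0$, then $T=0$.
\end{lemma}
\begin{proof}
Let $v$ be a local holomorphic vector field generating the foliation. Away from the singular points, positivity and $T(\chi)=0$ give $T=\mu\cdot\ii\,v\wedge\bar v$ for a positive measure $\mu$. Since $T$ is closed, $\int vf\,\rd\mu=\int\bar vf\,\rd\mu=0$ for all test functions $f$. So $\mu$ is invariant under the complex flow of $v$.

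Near a singular point, Poincar\'e's linearization theorem lets us take $v=\alpha_1y_1\partial_{y_1}+\alpha_2y_2\partial_{y_2}$ with $\alpha_1/\alpha_2\notin\RR$. In a suitable direction of complex time, the flow rotates $y_1$ and contracts $y_2$. This flow maps the set $\{\varepsilon\le|y_1|\le r,\ |y_2|\le r\}$, which has finite measure, into itself. So on this set $\mu$ is concentrated on $\{y_2=0\}$. The same holds with $y_1$ and $y_2$ exchanged.

Near the singular point, $T$ is therefore supported on the two axes, and it equals $m_1[y_1=0]+m_2[y_2=0]$ with $m_j\ge0$. Suppose that some $m_j>0$. By Siu's theorem \cite{Siu}, the set where the Lelong number of $T$ is at least $m_j$ is algebraic. It contains an axis, so it contains an invariant algebraic curve, which is impossible. Thus $T$ vanishes near the singular points.

Away from the singular points, a partition of unity gives a global $(1,0)$-form $\nu$ with $\kappa=\nu\wedge\theta$. Applying $\bar\partial$ to $\rd\theta=(\nu+\partial\varphi)\wedge\theta$ shows that $\omega_0=\ii\,\rd\nu$ along the leaves; this is Bott's vanishing argument. Cut $\nu$ off near the singular points, outside the support of $T$. Then $T(\omega_0)=T(\ii\,\rd\nu)=0$, so $T=0$.
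\end{proof}

\begin{lemma}\label{lem:HB}
There is a real $1$-form $\beta$ on $\CP^2$ such that $\chi+\rd\beta$ is positive on every complex tangent line.
\end{lemma}
\begin{proof}
We follow Sullivan \cite{Sul}. The $2$-forms that are positive on complex lines form an open convex cone. Suppose that it is disjoint from the affine space $\chi+\rd\Omega^1$. By the Hahn--Banach theorem, there is a current $T\ne0$ that is non-negative on the cone and non-positive on the affine space. The first condition says that $T$ is positive of bidimension $(1,1)$. The second says that $T$ is closed and $T(\chi)\le0$. As $\chi\ge0$, we get $T(\chi)=0$, contradicting Lemma \ref{lem:current}.
\end{proof}

\begin{prop}\label{prop:exist}
Let $k\ge4$ and $\lambda_0=\frac{\ii}{2}(\bar\partial-\partial)\rho$. For large $r$, the form
\[
\lambda=\lambda_0+\ii(\Theta-\bar\Theta)+\beta
\]
makes $\{\rho\le r^2\}\subset\cO(-k)$ an exact filling of $(L(k;1,1,1),\xistd)$.
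\end{prop}
\begin{proof}
Put $\tau=\rd w+w\,\partial\varphi$. Then
\[
\rd\lambda_0=\ii\,e^\varphi\tau\wedge\bar\tau+\rho\,\omega_0,\qquad\rd\Theta=\tau\wedge\theta+w\kappa .
\]
Completing the square with $\zeta=\tau+e^{-\varphi}\bar\theta$, we obtain
\[
\rd\lambda=\ii\,e^\varphi\zeta\wedge\bar\zeta+\Omega,\qquad\Omega=\rho\,\omega_0+(\chi+\rd\beta)+\ii(w\kappa-\bar w\bar\kappa).
\]
At each point, $\Omega$ is the pullback of a $2$-form on the tangent space of $\CP^2$. Its last term has type $(2,0)+(0,2)$, so it vanishes on complex lines. By Lemma \ref{lem:HB}, $\Omega$ is positive on complex lines, and hence $\Omega^2$ is a positive multiple of $\omega_0^2$. Therefore
\[
(\rd\lambda)^3=3\,\ii\,e^\varphi\,\rd w\wedge\rd\bar w\wedge\Omega^2>0
\]
on all of $\cO(-k)$.

Pulling back by the scaling $w\mapsto rw$ and dividing by $r^2$ turns $\lambda$ into $\lambda_0+r^{-1}\ii(\Theta-\bar\Theta)+r^{-2}\beta$. As $r\to\infty$, this converges smoothly to $\lambda_0$ near $\{\rho=1\}=L(k;1,1,1)$. The Liouville field of $\lambda_0$ points outwards there, and $\lambda_0$ defines $\xistd$. The claim follows from Gray stability.
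\end{proof}

\subsection{Non-existence for $k=3$}
\begin{prop}\label{prop:three}
$(L(3;1,1,1),\xistd)$ has no exact filling by a manifold.
\end{prop}

Suppose that $W$ is such a filling. Collapsing the Reeb circles of the round contact form gives a closed symplectic $6$-manifold $X$. It contains $D=\CP^2$ with normal bundle $\cO(3)$, and $[\omega]$ is a positive multiple of the class of $D$. We use almost complex structures that are standard near $D$. The \emph{degree} of a class $A$ is $D\cdot A$. It is positive for every non-constant holomorphic sphere.

We work modulo torsion and identify cycles with their Poincar\'e duals. Let $p$ be the class of a point and $\ell$ the class of a line in $D$. Then $\ell$ has degree $3$, $D^2=3\ell$ and $c_1(\ell)=6$. Let $K$ be the kernel of $H^2(X;\QQ)\to H^2(D;\QQ)$. Then
\[
H^2(X;\QQ)=\QQ D\oplus K,\qquad c_1(X)-2D\in K .
\]

Since $X$ has dimension $6$, it is semipositive. Its three-point Gromov--Witten invariants $\langle a,b,c\rangle_A$ of integral classes are integers, and the quantum product is associative. Iterated quantum products count spheres with fixed marked points \cite[Chapters 7 and 11]{MS}. We write $(a*b)_A$ for the contribution of the class $A$.

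\begin{lemma}\label{lem:count}
For a class $B$ of degree $1$, put $\psi_B=(p*D)_B$. Then $(p*\ell)_B=0$, and
\begin{equation}\label{eqn:one}
\sum_{\deg B=1}\langle p,\ell,\psi_B\rangle_{\ell-B}=1 .
\end{equation}
\end{lemma}
\begin{proof}
Choose two points $p_1,p_2$ and a line $L$ in $D$, pairwise disjoint. A stable curve of degree $1$ meets $D$ only once, so $(p*\ell)_B=0$.

Next we compute $\int_X(p*p*\ell*D)_\ell$. Consider stable maps in class $\ell$ with a parametrized principal component and four fixed marked points $t_1,\ldots,t_4$, which are mapped to $p_1,p_2,L,D$. Each marked point lies on the principal component or on a bubble tree attached at $t_i$.

First suppose that no non-constant component lies in $D$. If the principal component is not contained in $D$, then each $t_i$ accounts for an intersection with $D$, on that component or on the tree. So the degree is at least $4$. If the principal component is a point of $D$, then it misses two of $p_1,p_2,L$. The two corresponding trees each meet $D$ in two distinct points, and the degree is again at least $4$. Both cases are impossible.

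So some non-constant component lies in $D$. It is a line, and it is the only non-constant component. It is also the principal component, since otherwise two of $t_1,t_2,t_3$ would have the same image. There is exactly one such parametrized line. It is cut out transversely with positive sign: this is clear inside $D$, and a section of the normal bundle $\cO(3)$ that vanishes at four points is zero. Hence $\int_X(p*p*\ell*D)_\ell=1$.

By associativity, this number is also $\sum_{A+B=\ell}\int_X(p*\ell)_A\cup(p*D)_B$. Here $(p*\ell)_A=0$ if $\deg A\le1$, and $(p*D)_0=0$. This gives \eqref{eqn:one}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
Spheres of degree $1$ are simple, cannot bubble, and do not stay near $D$. For generic $J$, those in a class $B$ thus form a closed oriented manifold $\cM_B$ of dimension $2c_1(B)$. Let $\pi\colon\cU_B\to\cM_B$ be the universal $S^2$-bundle and $\ev\colon\cU_B\to X$ the evaluation map. The preimage of $D$ is a section of $\pi$, which gives a map $\cM_B\to D$. Let $x$ be the pullback of the hyperplane class of $D$ to $\cM_B$ or to $\cU_B$.

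A class in $H^2(\cU_B;\QQ)$ is determined by its restrictions to a fiber and to the section. Therefore
\begin{equation}\label{eqn:LH}
\ev^*\alpha=\alpha(B)\,(\ev^*D-3x)\ \text{ for }\alpha\in K,\qquad\ev^*D\cup(\ev^*D-3x)=0 .
\end{equation}
Moreover $\psi_B=\ev_!(x^2)\in H^{8-2c_1(B)}(X)$.

\emph{Step 1: only classes with $c_1(B)=2$ contribute to \eqref{eqn:one}.} If $c_1(B)\le1$, then $x^2=0$. If $c_1(B)\ge4$, then $\psi_B$ is a multiple of the unit, and the corresponding term vanishes.

Let $c_1(B)=3$. Then $\psi_B\in H^2(X)$ and $\psi_B(\ell)=\langle p,D,\ell\rangle_B=0$, so $\psi_B\in K$. Suppose that $\psi_B(B)\ne0$. By \eqref{eqn:LH}, we then have $x=\ev^*\alpha$ for some $\alpha\in H^2(X;\QQ)$. This gives $\psi_B=\alpha^2\cup\ev_!(1)=0$, because $\ev_!(1)$ has degree $-2$, a contradiction. Hence $\psi_B(\ell-B)=0$, and the term vanishes by the divisor axiom.

If $c_1(B)=2$, then $\psi_B=N_B\,B$, where $N_B=\int_{\cM_B}x^2\in\ZZ$ is the degree of $\ev$. So \eqref{eqn:one} becomes
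\begin{equation}\label{eqn:two}
\sum_{\deg B=1,\ c_1(B)=2}N_B\,\langle p,\ell,B\rangle_{\ell-B}=1 .
\end{equation}
Fix a class $B$ in this sum with $N_B\ne0$.

\emph{Step 2: the case $K=0$.} Here $B$ is the only class of degree $1$, and $\ell=3B$. Then \eqref{eqn:two} reads $3N_B\langle p,B,B\rangle_{2B}=1$, which is impossible in the integers.

\emph{Step 3: the case $K\ne0$.} Since $N_B\ne0$, the map $\ev^*$ is injective on rational cohomology. By \eqref{eqn:LH}, $K$ is spanned by a class $E$ with $E(B)=1$. The class $c_1(X)-2D\in K$ vanishes on $B$, so $c_1(X)=2D$.

For any class $B'$ of degree $1$, integrating $\ev^*E^3$ over $\cU_{B'}$ and using \eqref{eqn:LH} gives
\[
N_{B'}\int_XE^3=9\,E(B')^3\,N_{B'} .
\]
Taking $B'=B$, we get $\int_XE^3=9$. It follows that $N_{B'}=0$ for every $B'\ne B$. Since $DE=0$ and $D^3,E^3\ne0$, the even rational cohomology of $X$ is generated by $D$ and $E$. By \eqref{eqn:LH}, every invariant of class $B'$ with even insertions is then a multiple of $\int_{\cM_{B'}}x^2=N_{B'}$. So these invariants vanish for $B'\ne B$.

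Put $A=\ell-B$. It has degree $2$ and $E(A)=-1$, so $A\ne2B$. Hence no splitting of $A$ into two classes of degree $1$ contributes to a product of even classes $a,b,c$, and
\[
((a*b)*c)_A=((a\cup b)*c)_A+(a*b)_A\cup c .
\]
The class $\alpha=D+2E$ vanishes on $A$. The divisor axiom and the identity $(p*D)*\alpha=(p*\alpha)*D$ thus give $(p*D)_A\cup\alpha=0$. As $(p*D)_A\in H^0(X)$, we conclude that $(p*D)_A=0$. Also $(D*D)_A=0$ for degree reasons. The identity $(D*D)*p=(p*D)*D$ now gives $3(\ell*p)_A=0$. So the left side of \eqref{eqn:two} vanishes, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
The case $k=2$ is contained in Theorem \ref{thm:unique}, and also in \cite{ZhoRP,GN}. The case $k=3$ is Proposition \ref{prop:three}, and the case $k\ge4$ is Proposition \ref{prop:exist}.
\end{proof}

\begin{thebibliography}{BEH{+}03}
\bibitem[BEH{+}03]{BEHWZ} F.~Bourgeois, Y.~Eliashberg, H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003).
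\bibitem[BO17]{BO} F.~Bourgeois and A.~Oancea, \emph{$S^1$-equivariant symplectic homology and linearized contact homology}, Int. Math. Res. Not. (2017).
\bibitem[Bru06]{Bru} M.~Brunella, \emph{Inexistence of invariant measures for generic rational differential equations in the complex domain}, Bol. Soc. Mat. Mexicana 12 (2006).
\bibitem[CFM08]{CFM} G.~Cavalcanti, M.~Fern\'andez and V.~Mu\~noz, \emph{Symplectic resolutions, Lefschetz property and formality}, Adv. Math. 218 (2008).
\bibitem[CR02]{CR} W.~Chen and Y.~Ruan, \emph{Orbifold Gromov--Witten theory}, Contemp. Math. 310 (2002).
\bibitem[Flo89]{Flo} A.~Floer, \emph{Symplectic fixed points and holomorphic spheres}, Comm. Math. Phys. 120 (1989).
\bibitem[FS10]{FS} J.~E.~Forn\ae ss and N.~Sibony, \emph{Unique ergodicity of harmonic currents on singular foliations of $\mathbb P^2$}, Geom. Funct. Anal. 19 (2010).
\bibitem[GN22]{GN} P.~Ghiggini and K.~Niederkr\"uger, \emph{On the symplectic fillings of standard real projective spaces}, J. Fixed Point Theory Appl. 24 (2022).
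\bibitem[GZ21]{GZ} F.~Gironella and Z.~Zhou, \emph{Exact orbifold fillings of contact manifolds}, arXiv:2108.12247.
\bibitem[Giv95]{Giv} A.~Givental, \emph{Homological geometry I. Projective hypersurfaces}, Selecta Math. 1 (1995).
\bibitem[Jou79]{Jou} J.-P.~Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.
\bibitem[Lis08]{Lis} P.~Lisca, \emph{On symplectic fillings of lens spaces}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem[McD91]{McD} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).
\bibitem[MS12]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem[Mil66]{Mil} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966).
\bibitem[Mit95]{Mit} Y.~Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995).
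\bibitem[Sch71]{Sch} M.~Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. 14 (1971).
\bibitem[Sei16]{Sei} P.~Seidel, \emph{Connections on equivariant Hamiltonian Floer cohomology}, arXiv:1612.07460.
\bibitem[Siu74]{Siu} Y.-T.~Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974).
\bibitem[Sul76]{Sul} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).
\bibitem[Wol11]{Wol} J.~A.~Wolf, \emph{Spaces of constant curvature}, 6th ed., AMS Chelsea, 2011.
\bibitem[Zho21a]{ZhoRP} Z.~Zhou, \emph{$(\RP^{2n-1},\xistd)$ is not exactly fillable for $n\ne2^k$}, Geom. Topol. 25 (2021).
\bibitem[Zho21b]{ZhoI} Z.~Zhou, \emph{Symplectic fillings of asymptotically dynamically convex manifolds I}, J. Topol. 14 (2021).
\bibitem[Zho22a]{ZhoII} Z.~Zhou, \emph{Symplectic fillings of asymptotically dynamically convex manifolds II -- $k$-dilations}, Adv. Math. 406 (2022).
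\bibitem[Zho22b]{ZhoQ} Z.~Zhou, \emph{On fillings of contact links of quotient singularities}, arXiv:2208.06086.
\bibitem[Zho26]{ZhoCP} Z.~Zhou, \emph{Symplectic $\CP^n$ recognition and filling rigidity via Rabinowitz Floer homology}, arXiv:2611.23833.
\end{thebibliography}

\end{document}
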